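\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ad}{\operatorname{ad}}

\title{Controllability and nearly optimal mixing of a Stokes flow between two eccentric cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract}: Stirring a very viscous fluid by moving the walls of its container is hindered by the reversibility of the flow and by the adherence of the fluid to the walls. We study the journal bearing, the Stokes flow between two rotating eccentric cylinders, for every ratio of the radii and every eccentricity outside a discrete set. We prove that the two rotations control any finite number of fluid particles. We then show that almost every rectangular stroke, repeated with an arbitrarily small random error, mixes the whole fluid at the rate $(\log t)^2/t$, in the norm dual to $BV\cap L^\infty$. No protocol with bounded angular velocities does better than $1/t$ in this norm.

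\section{Introduction}

The study of mixing at low Reynolds number took its present form when H. Aref \cite{Aref} observed that a simple time-dependent flow can have chaotic particle paths. The first Stokes flow to be examined from this point of view was the journal bearing, in the computations of H. Aref and S. Balachandar \cite{AB} and the experiments of J. Chaiken, R. Chevray, M. Tabor and Q. M. Tan \cite{CCTT}. It has been a standard test case ever since \cite{SO,KW}. Periodic protocols usually leave unmixed islands, and M. Liu, F. J. Muzzio and R. L. Peskin \cite{LMP} gave numerical evidence that aperiodic protocols remove the islands of chaotic flows. Later, J. Arrieta et al. \cite{Arrieta} studied numerically the protocols in which both cylinders return to their initial positions, as the limbs of a swimmer do after a stroke.

Walls limit what a mixer can achieve. In the experiments of E. Gouillart et al. \cite{Gouillart}, a layer of thickness $1/t$ remains unmixed along the container. For centered short-correlated random flows, M. Chertkov and V. Lebedev \cite{CL} predicted a thicker layer, of size $t^{-1/2}$. A steady rotation of the container restores exponential decay in the core, but it isolates the core from a ring of fluid near the wall \cite{GTD}.

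Rigorous results concern other flows. R. S. MacKay \cite{MacKay} constructed a smooth mixing field with no-slip boundary and noted that such fields mix at most algebraically. He left open how to drive his example. J. Springham and R. Sturman \cite{SS} obtained the rate $1/n$ for a piecewise linear linked twist map. The universal mixers of T. Elgindi and A. Zlato\v{s} \cite{EZ} are prescribed fields of limited regularity. Almost sure exponential mixing is known for many random flows on manifolds without boundary, following D. Dolgopyat, V. Kaloshin and L. Koralov \cite{DKK}, J. Bedrossian, A. Blumenthal and S. Punshon-Smith \cite{BBPS}, and A. Blumenthal, M. Coti Zelati and R. Gvalani \cite{BCG}; see \cite{NS,DN,Shi} for recent examples. On the control side, O. Glass and T. Horsin \cite{GH} move patches of a Stokes fluid with an infinite dimensional boundary control, and the works \cite{Walker,Shum} steer a few particles with a moving sphere. To our knowledge, no Stokes flow driven by rigid walls has been proved to mix the whole fluid, and the best rate for such a device was unknown.

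Our aim is to answer both questions for the journal bearing. We use the idea by which F. Alouges and L. Giraldi \cite{AG} showed that a wall enlarges the reachable set of a swimmer. A boundary breaks the symmetry that prevents controllability, the Lie brackets are computed in an asymptotic regime, and analyticity carries the conclusion elsewhere. Here the symmetry is that of concentric cylinders, and the asymptotic regime is the vicinity of the walls. To pass from controllability to mixing we follow \cite{DKK,BBPS,BCG} in studying several particles driven by the same noise. Their geometric ergodicity is not available near a no-slip wall, and we replace it by an exchange argument for four particles.

Section \ref{s2} describes the mixer and Section \ref{s3} states the results. Section \ref{s4} collects the properties of the flow and reduces controllability to a rank condition. Section \ref{s5} treats finitely many particles, and Section \ref{s6} treats a passive scalar. Section \ref{s7} lists what remains open.

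\section{The mixer}\label{s2}

\subsection{The journal bearing}

The fluid fills the open plane region $\Omega$ between a circle $\Gamma_1$ of radius $r\in(0,1)$ and a circle $\Gamma_2$ of radius $1$. The centers are at distance $e(1-r)$, where $e\in(0,1)$ is the eccentricity. The area is normalized so that $|\Omega|=1$.

Let $X_i$ be the solution of the Stokes equations with no-slip conditions when $\Gamma_i$ turns about its center with unit angular velocity and the other wall is at rest. Its flow is denoted by $\varphi^i_t$. A \emph{protocol} is a pair of locally integrable angular velocities $(\omega_1,\omega_2)$. The particles follow
\begin{equation}\label{ode}
\dot x=\omega_1(t)X_1(x)+\omega_2(t)X_2(x).
\end{equation}
The flow map $\Phi_t$ preserves the area. A passive scalar $\rho$, of mean $\bar\rho$, becomes $\rho_t=\rho\circ\Phi_t^{-1}$. If $e$ were zero, every particle would stay on a circle. We make the following assumption, which is generic by Proposition \ref{generic}:
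\begin{equation}\tag{H}
X_1\text{ and }X_2\text{ have no common zero in }\Omega.
\end{equation}

Near $\Gamma_i$ we use the polar angle $\theta$ about its center and the coordinate $s=\frac12|\varrho^2-\varrho_i^2|$, where $\varrho$ is the polar radius and $\varrho_i$ the radius of $\Gamma_i$. The area element is a constant multiple of $d\theta\,ds$. We fix a smooth positive function $z$ on $\Omega$, equal to $1/s$ near each wall, and call it the \emph{depth}. The wall shear $\sigma_i$ is defined by
\[
X_j=\big(s\,\sigma_i(\theta)+O(s^2)\big)\partial_\theta+O(s^2)\partial_s\quad\text{near }\Gamma_i,\qquad j\ne i .
\]

\subsection{The strokes}

The \emph{rectangular stroke} with sides $(a,b)\in\R^2$ is the map
\[
f_{a,b}=\varphi^2_{-b}\circ\varphi^1_{-a}\circ\varphi^2_{b}\circ\varphi^1_{a}.
\]
We perform it in unit time, each side lasting $1/4$. It brings both cylinders back to their initial positions.

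Let $\mu$ be an absolutely continuous probability on $\R^2$ with compact support. The \emph{random protocol of law $\mu$} performs the strokes $f_{a_n,b_n}$, $n\ge1$, where the $(a_n,b_n)$ are independent with law $\mu$. Its angular velocities are bounded. We call $\mu$ \emph{regular} if all the zeros of the two periodic functions
\begin{equation}\label{Abar}
\bar A_1(\theta)=\int b\,\big(\sigma_1(\theta+a)-\sigma_1(\theta)\big)\,d\mu,\qquad
\bar A_2(\theta)=\int a\,\big(\sigma_2(\theta)-\sigma_2(\theta+b)\big)\,d\mu
\end{equation}
are simple. These functions are the mean shears produced by one stroke on the walls.

\section{The main results}\label{s3}

The three theorems below assume (H). We denote by $\Omega^{(k)}$ the connected manifold of ordered $k$-tuples of distinct points of $\Omega$.

\begin{theorem}\label{T1}
Let $k\geq1$ and let $(x_1,\dots,x_k)$ and $(y_1,\dots,y_k)$ belong to $\Omega^{(k)}$. There is a finite sequence of rectangular strokes and reversed rectangular strokes that carries $x_j$ to $y_j$ for every $j$.
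\end{theorem}

\begin{theorem}\label{T2}
For every random protocol there is $\lambda>0$ such that, for every $x\in\Omega$, almost surely $\frac1n\log|D\Phi_n(x)|\to\lambda$. The same holds for the classical alternating protocol, in which $f_{a,b}$ is replaced by $\varphi^2_b\circ\varphi^1_a$.
\end{theorem}

To measure mixing, we set
\[
\|g\|=\|g\|_{L^\infty}+|Dg|(\Omega),\qquad \|\rho\|_*=\sup_{\|g\|\le1}\int_\Omega\rho\, g ,
\]
where $|Dg|(\Omega)$ is the total variation. If $\rho$ is the indicator function of a set $E$, then $\|\rho_t-\bar\rho\|_*$ controls $|\Phi_t(E)\cap E'|-|E||E'|$ for all sets $E'$ of bounded perimeter.

\begin{theorem}\label{T3}
\emph{(i)} Let $\mu$ be regular. There are a constant $C$ and an almost surely finite time $t_0$ such that the random protocol satisfies
\[
\|\rho_t-\bar\rho\|_*\le C\,\frac{(\log t)^2}{t}\,\|\rho\|\qquad\text{for all }t\ge t_0\text{ and all }\rho\in BV\cap L^\infty(\Omega).
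\]
\emph{(ii)} Let $\rho\ge0$ be bounded, nonzero and compactly supported in $\Omega$. There is $c>0$ such that, for every protocol and every $t\geq0$,
\[
\|\rho_t-\bar\rho\|_*\ge c\,\Big(1+\int_0^t(|\omega_1|+|\omega_2|)\Big)^{-1}.
\]
\end{theorem}

Part (ii) is the known obstruction of \cite{MacKay,Gouillart}, written in our norm. Part (i) shows that it is the only obstruction, up to a logarithmic factor. The hypotheses are mild, in the following sense.

\begin{proposition}\label{generic}
\emph{(i)} For every $r$, the eccentricities for which \emph{(H)} fails form a set with no accumulation point in $[0,1)$.

\emph{(ii)} For every $r$ and $e$, almost every $(a_0,b_0)\in\R^2$ has a neighborhood such that every law $\mu$ supported in it is regular.
\end{proposition}

\begin{remark}
Theorem \ref{T3} also gives $\|\rho_t-\bar\rho\|_{(H^1)'}\le C_\varepsilon t^{-1+\varepsilon}\|\rho\|_{H^1}$ for $t\ge t_0$ and every $\varepsilon>0$. Indeed, truncate $\rho$ and the test function at height $t^{\varepsilon/3}$, after normalizing them in $H^1$. The remainders are $O(1/t)$ in $L^2$, because $H^1(\Omega)\subset L^p(\Omega)$ for all finite $p$.
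\end{remark}

Proposition \ref{generic} is proved in Section \ref{s4}, Theorems \ref{T1} and \ref{T2} in Section \ref{s5}, and Theorem \ref{T3} in Section \ref{s6}.

\section{Mathematical setting of the problem}\label{s4}

\subsection{Description of the flow}

We recall the exact solution \cite{Jeffery,BR} in a convenient basis. In this subsection $(x,y)$ are Cartesian coordinates. After a similarity, $\Omega=\{\xi_2<\xi<\xi_1\}$ with $\xi_2>0$ in the bipolar coordinates
\[
x=\frac{\sinh\xi}{q},\qquad y=\frac{\sin\eta}{q},\qquad q=\cosh\xi-\cos\eta ,
\]
whose scale factor is $1/q$. The wall $\Gamma_i$ is $\{\xi=\xi_i\}$. Put $\gamma(\xi)=\frac12\sinh(2\xi-\xi_1-\xi_2)$ and
\begin{align*}
\alpha&=\gamma-\xi\cosh(\xi_1-\xi_2),\\
\beta_0&=\xi\sinh\xi+c_1\sinh\xi+c_2\cosh\xi,\\
\beta_*&=-\gamma\cosh\xi+c_3\sinh\xi+c_4\cosh\xi,
\end{align*}
where the constants are chosen so that $\beta_0$ and $\beta_*$ vanish at $\xi_1$ and $\xi_2$. The derivative $\alpha'$ has simple zeros at $\xi_1,\xi_2$ and is negative between them. Since $c_2\neq0$, the function $\beta_0/\sinh\xi=\xi+c_1+c_2\coth\xi$ has a nonvanishing second derivative. Hence $\beta_0$ has simple zeros at $\xi_1,\xi_2$ and no zero between them. Define
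\[
\psi_0=\beta_0/q,\qquad \psi_*=\alpha+\beta_*/q .
\]

With $w=x+iy$, these functions are linear combinations of $1$, $x$, $|w|^2$, $\xi$, $\xi x$ and
\[
\frac{2\exp(\mp2\xi)\cos\eta}{q}=|w\mp1|^2\operatorname{Re}\Big(\frac{w-1}{w+1}\Big)^{\pm1}.
\]
The Laplacian of each of these is the real part of a single-valued holomorphic function in $\Omega$. So $\psi_0$ and $\psi_*$ are stream functions of Stokes flows with single-valued pressure. On $\Gamma_i$ they are constant, and their normal derivatives are the constants $\beta_0'(\xi_i)$ and $\beta_*'(\xi_i)$. They are independent modulo constants, since only $\psi_*$ takes different values on the two walls. By uniqueness, they span the same plane modulo constants as the stream functions $\psi_1,\psi_2$ of $X_1,X_2$. In particular $X_1$ and $X_2$ are analytic on $\overline\Omega$.

\begin{lemma}\label{nocurve}
There is no nontrivial arc in $\Omega$ on which both $\psi_1$ and $\psi_2$ are constant.
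\end{lemma}

\begin{proof}
Suppose that $\psi_0=c$ and $\psi_*=c'$ on such an arc. Then $c\ne0$ and $q=\beta_0(\xi)/c$, so $\xi$ is not constant on the arc. It follows that $c\beta_*=(c'-\alpha)\beta_0$ on an interval, and hence on $\R$. The left side is a combination of exponentials. The right side contains $\xi^2\sinh\xi$ with a nonzero coefficient, which is a contradiction.
\end{proof}

\begin{lemma}\label{shear}
The function $\sigma_i'$ is nonconstant and its least period is $2\pi$.
\end{lemma}

\begin{proof}
Let $j\ne i$ and write $\psi_j=\tilde\alpha+\tilde\beta/q$, with $\tilde\alpha$ a multiple of $\alpha$. This multiple is not zero, because the flow of $\psi_0$ moves both walls. At $\xi_i$ we have $\tilde\alpha'=\tilde\beta=\tilde\beta'=0$ and $\tilde\alpha''\ne0$. Up to a nonzero factor, $\sigma_i$ is the vorticity on $\Gamma_i$, namely
\[
\tilde\alpha''(\xi_i)\,q^2+\tilde\beta''(\xi_i)\,q,\qquad\text{where}\quad q=\frac{\sinh^2\xi_i}{\cosh\xi_i+\cos\theta}\ \text{ on }\Gamma_i .
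\]
Thus $\sigma_i'$ is meromorphic in $\theta$, and its poles are exactly the points $\pi\pm\sqrt{-1}\,\xi_i$ modulo $2\pi$. A real period must preserve this set.
\end{proof}

\begin{proof}[Proof of Proposition \ref{generic}]
(i) Since $\partial_\eta\psi_0=-\beta_0\sin\eta/q^2$, the critical points of $\psi_0$ lie on the axis $y=0$. The axis meets $\Omega$ in two segments, one in $(0,1)$ and one in $(1,\infty)$. On them $\xi=\log|(x+1)/(x-1)|$ and
\[
\partial_x^2\psi_0=\frac{4}{(1-x^2)^2}+c_2 .
\]
So $\partial_x\psi_0$ is strictly convex or strictly concave on each segment, and it has opposite signs at the two ends. It therefore has exactly one zero on each segment. These zeros $x_\pm$ are simple, so they are analytic in $e$.

By symmetry $\partial_y\psi_*=0$ on the axis. Hence (H) fails exactly when the analytic function $e\mapsto\partial_x\psi_*(x_+,0)\,\partial_x\psi_*(x_-,0)$ vanishes. As $e\to0$, the fields $X_1,X_2$ converge uniformly to the two concentric Couette flows, by the continuous dependence of the Stokes problem on the domain. One of these flows vanishes only on the outer wall and the other only on the inner wall. So (H) holds for small $e$, and (i) follows.

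(ii) Let $F(\theta,a)=\sigma_1(\theta+a)-\sigma_1(\theta)$. Where $\sigma_1'(\theta+a)\ne0$, the set $\{F=0\}$ is locally a graph $a=a(\theta)$, and the multiple zeros of $F(\cdot,a)$ are the critical points of this graph. By Sard's theorem they occur for a null set of $a$. At any other multiple zero, $\sigma_1'(\theta+a)=\sigma_1'(\theta)=0$, which allows only finitely many $a$ modulo $2\pi$.

So $b_0F(\cdot,a_0)$ has only simple zeros for almost every $(a_0,b_0)$. This property is open in the $C^1$ topology, and it passes to $\bar A_1$ when $\mu$ is supported near $(a_0,b_0)$. The same argument applies to $\bar A_2$.
\end{proof}

\subsection{Equation of motion and Lie brackets}

From now on we assume (H). The system \eqref{ode} is driftless and analytic. It acts diagonally on $\Omega^{(k)}$, and it acts on the space of frames $\mathcal F=\Omega\times SL_2(\R)$ by $(x,R)\mapsto(\Phi(x),D\Phi(x)R)$. The letter $\M$ stands for any of these manifolds, and a vector field on $\Omega$ is identified with its lift to $\M$.

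Let $\mathfrak g$ be the Lie algebra generated by $X_1,X_2$, and let $\mathfrak a$ be its ideal generated by $[X_1,X_2]$. Their values at $p\in\M$ are denoted by $\mathfrak g(p)$ and $\mathfrak a(p)$. An \emph{orbit} is an orbit of the group generated by the flows of the linear combinations of $X_1$ and $X_2$.

\begin{theorem}[Hermann--Nagano, see \cite{Jurdjevic}]
Each orbit is a connected immersed analytic submanifold of $\M$, and its tangent space at $p$ is $\mathfrak g(p)$.
\end{theorem}

In $\Omega$ there is no orbit of dimension $0$, by (H). Along an orbit of dimension $1$ the fields $X_1,X_2$ would be parallel, so $\psi_1,\psi_2$ would be constant, against Lemma \ref{nocurve}. All orbits are therefore open, and \emph{$\Omega$ is a single orbit}.

Let $\varphi_t$ be the flow of a combination $X$ of $X_1,X_2$, and let $W\in\mathfrak g$. Then
\begin{equation}\label{pull}
(\varphi_t^*W-W)(p)\in\mathfrak a(p)\qquad\text{for all }t\in\R,\ p\in\M .
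\end{equation}
Indeed, the left side is analytic in $t$, and its derivatives at $0$ are the vectors $(\ad_X^jW)(p)$, $j\ge1$. Taking $W\in\mathfrak a$, we see that $\dim\mathfrak a(p)$ is constant along each orbit. All our results rest on the next statement.

\begin{lemma}\label{rank}
For $\M=\Omega^{(k)}$ and for $\M=\mathcal F$, one has $\mathfrak a(p)=T_p\M$ at every point $p$.
\end{lemma}

\section{Finitely many particles}\label{s5}

Subsection \ref{collars} describes the streamlines near the walls, and Subsection \ref{prank} deduces Lemma \ref{rank}. Subsection \ref{prandom} turns the rank condition into properties of the strokes. Subsection \ref{plyap} proves Theorem \ref{T2}.

\subsection{Expansion near the walls}\label{collars}

Let $X=X_1+\kappa X_2$ with $0<\kappa<1$, and let $\varphi_t$ be its flow. Its stream function is $\psi=\psi_1+\kappa\psi_2$. Near $\Gamma_i$,
\[
X=\big(\omega_i+s\,\sigma(\theta)+O(s^2)\big)\partial_\theta+O(s^2)\partial_s,\qquad(\omega_1,\omega_2)=(1,\kappa).
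\]
The mean $\langle\sigma\rangle$ is a nonzero multiple of the torque exerted on $\Gamma_i$. This torque is linear in $(\omega_1,\omega_2)$. It is not zero when $\Gamma_i$ turns alone, since the dissipation is positive. So $\langle\sigma\rangle\ne0$ on both walls for all but at most two values of $\kappa$. We call such a $\kappa$ \emph{admissible}, and we fix one. We also set
\[
J=d\psi(X_2)=d\psi_1(X_2)=-d\psi_2(X_1).
\]

\begin{lemma}\label{collar}
There is a neighborhood $\mathcal U$ of the walls in $\Omega$, made of closed streamlines of $X$, with the following properties.
\begin{enumerate}
\item The period $T$ satisfies $T':=dT/d\psi\ne0$, and it takes different values on different streamlines of $\mathcal U$.
\item For $x\in\mathcal U$, the function $t\mapsto J(\varphi_tx)$ is nonconstant and its least period is $T(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\omega_i\neq0$, the streamlines near $\Gamma_i$ are closed, and $T$ is a smooth function of $\psi$ up to the wall. On the streamline through $(\theta,s)=(0,s_0)$ we have $s=s_0+O(s_0^2)$. Therefore
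\[
T=\frac{2\pi}{\omega_i}-\frac{2\pi\langle\sigma\rangle}{\omega_i^2}\,s_0+O(s_0^2).
\]
As $\omega_1\ne\omega_2$, this gives the first property.

For $j\ne i$, the function $\psi_j$ equals a constant plus $\pm\frac12s^2\sigma_i(\theta)+O(s^3)$. Hence $J=\pm\frac12s^2\sigma_i'(\theta)+O(s^3)$. For $x=(0,s_0)$ and $s_0\to0$, the $1$-periodic function $\vartheta\mapsto s_0^{-2}J(\varphi_{\vartheta T}x)$ thus converges uniformly to $\pm\frac12\sigma_i'(2\pi\vartheta)$. By Lemma \ref{shear}, the limit has finitely many nonzero Fourier coefficients whose indices have greatest common divisor $1$. These coefficients remain nonzero for small $s_0$, which gives the second property.
\end{proof}

In $\mathcal U$ we use coordinates $(\psi,\vartheta)$, $\vartheta\in\R/\mathbf Z$, in which $X=\nu(\psi)\partial_\vartheta$ with $\nu=1/T$. Writing $X_2=J\partial_\psi+H\partial_\vartheta$, we get
\begin{equation}\label{twist}
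\varphi_t^*X_2=(J\circ\varphi_t)\,\partial_\psi+\big(H\circ\varphi_t-t\nu'\,J\circ\varphi_t\big)\,\partial_\vartheta .
\end{equation}

\subsection{Dimension of the Lie algebra}\label{prank}

\begin{proof}[Proof of Lemma \ref{rank} for $\Omega^{(k)}$]
Let $\mathcal O$ be an orbit. It is enough to find one point of $\mathcal O$ where $\mathfrak a$ has full rank.

\emph{Step 1: $\mathcal O$ meets $\mathcal U^k$.} The closure of $\mathcal O$ in $\overline\Omega^k$ is compact and invariant. Choose in it a point with as many coordinates as possible on the walls. If one coordinate were in $\Omega$, we could drive it toward a wall, because $\Omega$ is a single orbit. The coordinates lying on the walls would stay there, and a limit point would contradict maximality. So all the coordinates are on the walls. Hence $\mathcal O'=\mathcal O\cap\mathcal U^k$ is a nonempty open subset of $\mathcal O$, and it is invariant under $\varphi_t$.

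\emph{Step 2: the periods can be made incommensurable.} Let $i\ne j$ and $c>0$. Suppose that $T(x_i)=cT(x_j)$ on a nonempty open subset of $\mathcal O'$. We may take this subset invariant under $\varphi_t$. The field $X_2$ is tangent to $\mathcal O$, and differentiating along it gives
\[
T'(x_i)\,J(\varphi_tx_i)=c\,T'(x_j)\,J(\varphi_tx_j)\qquad\text{for all }t .
\]
Comparing least periods, we obtain $T(x_i)=T(x_j)$. By Lemma \ref{collar}, $c=1$ and $x_j=\varphi_\tau x_i$ for some $\tau$. The identity then says that $\tau$ is a period of $t\mapsto J(\varphi_tx_i)$. So $x_j=x_i$, which is impossible. By Baire's theorem, there is $p=(x_1,\dots,x_k)\in\mathcal O'$ at which all the ratios $T(x_i)/T(x_j)$, $i\neq j$, are irrational.

\emph{Step 3: the rank at $p$.} Let the covector $\sum_j(u_j\,d\psi+v_j\,d\vartheta)_{x_j}$ annihilate $\mathfrak a(p)$. By \eqref{pull} and \eqref{twist}, the function
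\[
\sum_j\Big(u_jJ(\varphi_tx_j)+v_jH(\varphi_tx_j)-t\,v_j\,\nu'(x_j)J(\varphi_tx_j)\Big)
\]
is constant in $t$. Dividing by $t$, we find $\sum_jv_j\nu'(x_j)J(\varphi_tx_j)\to0$ as $t\to\infty$. Each function $J(\varphi_tx_j)$ has a nonzero frequency, and it shares no nonzero frequency with the others. Taking the time average against that frequency gives $v_j=0$. Then $\sum_ju_jJ(\varphi_tx_j)$ is constant, and the same average gives $u_j=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{rank} for $\mathcal F$]
The space $\mathfrak a(x,\mathrm{Id})$ consists of the $1$-jets $(W(x),DW(x))$ with $W\in\mathfrak a$. By the case $k=1$, it projects onto $T_x\Omega$. The set $\mathfrak h=\{DW(x):W\in\mathfrak a,\ W(x)=0\}$ is a subalgebra of $\mathfrak{sl}_2$. It suffices to prove $\mathfrak h=\mathfrak{sl}_2$ at one point $x$. Indeed, the lifted fields commute with right multiplication in $SL_2(\R)$, and $\Omega$ is a single orbit.

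Take two admissible values of $\kappa$, with fields $X$ and $\tilde X$. Choose $x$ in both sets $\mathcal U$, at a point where the nonzero analytic functions $J$, $XJ$ and $\tilde XJ$ do not vanish. Let $T$ be the number $T(x)$, and put
\[
W=\varphi_{2T}^*X_2-2\varphi_T^*X_2+X_2 .
\]
By \eqref{pull}, the $1$-jet of $W$ at $x$ belongs to $\mathfrak a(x,\mathrm{Id})$. By \eqref{twist}, every entry of the $1$-jet of $\varphi_{mT}^*X_2$ at $x$ is affine in the integer $m$, with one exception. The $\psi$-derivative of the $\vartheta$-component contains the term $-m^2T^2\nu'^2\partial_\vartheta J$. Therefore
\[
W(x)=0,\qquad DW(x)=-2T^2\nu'^2\,\partial_\vartheta J(x)\ \partial_\vartheta\otimes d\psi .
\]
So $\mathfrak h$ contains a nilpotent matrix with range $\R X(x)$. In the same way it contains one with range $\R\tilde X(x)$. These two lines are different, since $J(x)\ne0$. Two such matrices generate $\mathfrak{sl}_2$.
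\end{proof}

\subsection{Sequences of strokes}\label{prandom}

The next lemma is proved by a classical argument of discrete time control \cite{JS}.

\begin{lemma}\label{subm}
Let $p\in\M$ and $m=\dim\M$. The map
\[
\mathcal E_m:(a_1,b_1,\dots,a_m,b_m)\mapsto f_{a_m,b_m}\circ\dots\circ f_{a_1,b_1}(p)
\]
is a submersion outside a closed null subset of $\R^{2m}$.
\end{lemma}

\begin{proof}
Let $d_n$ be the maximal rank of $\mathcal E_n$, with $d_0=0$. Since $f_{0,0}$ is the identity, $d_{n+1}\ge d_n$. By analyticity, it suffices to exclude $d_{n+1}=d_n<\dim\M$.

Suppose that this happens, and let $\mathcal E_n$ have rank $d_n$ at $\mathbf w$. Then $\mathcal E_{n+1}$ has constant rank near $(\mathbf w,0)$, so its local image is a submanifold $N$ of dimension $d_n$. The map $\mathcal E_n$ covers a neighborhood of $y=\mathcal E_n(\mathbf w)$ in $N$. Hence, for small $(a,b)$, the map $f_{a,b}$ sends a neighborhood of $y$ in $N$ into $N$. The fields
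\[
(\partial_bf_{a,b})\circ f_{a,b}^{-1}=(\varphi^2_b)^*(\varphi^1_a)^*X_2-X_2
\]
are therefore tangent to $N$ near $y$. So are their Taylor coefficients $\ad_{X_2}^j\ad_{X_1}^iX_2$, for $i\ge1$ and $j\ge0$, and so is the Lie algebra $\mathfrak b$ which these generate.

This algebra is stable under $\ad_{X_2}$. It is also stable under $\ad_{X_1}$, by induction on $j$ and the identity
\[
\ad_{X_1}\ad_{X_2}Y=\ad_{X_2}\ad_{X_1}Y+[[X_1,X_2],Y].
\]
Thus $\mathfrak b=\mathfrak a$, which contradicts Lemma \ref{rank}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Lemma \ref{subm}, every orbit in $\Omega^{(k)}$ of the group generated by the $f_{a,b}$ has an interior point. So every such orbit is open. Since $\Omega^{(k)}$ is connected, there is only one.
\end{proof}

We now fix a random protocol. At integer times it defines a Markov chain on each $\M$, whose transition operator is denoted by $P$. On $\Omega^{(k)}$ the product measure is invariant.

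\begin{lemma}\label{erg}
\emph{(i)} For $m=\dim\M$, the measure $P^m(p,\cdot)$ is absolutely continuous, and it depends continuously on $p$ in total variation.

\emph{(ii)} If $F$ is bounded and measurable on $\Omega^{(k)}$, then $P^nF\to\int F$ uniformly on compact sets.

\emph{(iii)} For every compact $K_0\subset\Omega^{(k)}$ and every $\varepsilon>0$, there is a compact $K\subset\Omega^{(k)}$ such that $P^n(p,K)\ge1-\varepsilon$ for all $p\in K_0$ and all $n\ge0$.
\end{lemma}

\begin{proof}
(i) Fix $p_0$. By Lemma \ref{subm}, the density of $\mu^{\otimes m}$ can be approximated in $L^1$ by a finite sum of continuous functions, each compactly supported in a chart where $\mathcal E_m$ is a submersion for all $p$ near $p_0$. By the implicit function theorem, the image of each term has a compactly supported density which is jointly continuous in $p$ and in the image point. This proves (i).

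(ii) We may assume that $\int F=0$. By (i), the sequence $(P^nF)_{n\ge m}$ is bounded and locally equicontinuous. Let $G$ be a locally uniform limit of a subsequence. The norms $\|P^nF\|_{L^2}$ are nonincreasing, so $\|P^mG\|_{L^2}=\|G\|_{L^2}$. The continuous nonnegative function $P^m(G^2)-(P^mG)^2$ then has zero integral, and it vanishes everywhere.

This means that $P^m(p,\cdot)$ is carried by the level set $\{G=P^mG(p)\}$, which therefore has positive measure. Only countably many level sets can have positive measure. So the continuous function $P^mG$ is constant on the connected set $\Omega^{(k)}$. Its mean is zero, whence $P^mG=0$ and $G=0$.

(iii) For large $n$, apply (ii) to the indicator function of a compact set of measure greater than $1-\varepsilon/2$. The remaining values of $n$ are finitely many, and for them the chain stays in a compact set, because $\mu$ has compact support.
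\end{proof}

\subsection{The Lyapunov exponent}\label{plyap}

By Lemma \ref{erg}(ii), the area is an ergodic stationary measure on $\Omega$. By the multiplicative ergodic theorem \cite{Kifer}, $\frac1n\log|D\Phi_n(x)|$ converges to a constant $\lambda\ge0$ for almost every $x$, almost surely. If $\lambda>0$, then all tangent directions but one grow at the rate $\lambda$. We also use Furstenberg's criterion in the form due to F. Ledrappier \cite{Led} (see also \cite{BCG}):

\emph{If $\lambda=0$, there is a measurable family $(\pi_x)_{x\in\Omega}$ of probabilities on the projective line such that $Df_{a,b}(x)_*\pi_x=\pi_{f_{a,b}(x)}$ for almost every $x$ and $\mu$-almost every $(a,b)$.}

\begin{proof}[Proof of Theorem \ref{T2}]
Suppose that $\lambda=0$. For almost every $x$, the measure $P^5((x,\mathrm{Id}),\cdot)$ on $\mathcal F$ is carried by the set $\{(y,R):R_*\pi_x=\pi_y\}$. For fixed $y$, the matrices $R$ in this set form at most one coset of the stabilizer of $\pi_x$. This stabilizer is a proper closed subgroup of $SL_2(\R)$, so it has zero Haar measure. This contradicts Lemma \ref{erg}(i), and so $\lambda>0$. The convergence holds for every $x$, because $P^2(x,\cdot)$ is absolutely continuous.

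For the maps $\varphi^2_b\circ\varphi^1_a$, the proof of Lemma \ref{subm} shows directly that $X_1$ and $X_2$ are tangent to $N$, which again contradicts Lemma \ref{rank}. The rest of the proof is unchanged.
\end{proof}

\begin{lemma}\label{expand}
For every compact $K\subset\Omega$, one has $\frac1L\E\log|D\Phi_L(x)v|\to\lambda$ as $L\to\infty$, uniformly for $x\in K$ and $|v|=1$.
\end{lemma}

\begin{proof}
Take $x_j\in K$, unit vectors $v_j$ and $L_j\to\infty$. Consider the chain of a point and a tangent line started at $(x_j,\R v_j)$, and let $\Pi_j$ be the average of its laws at the times $0,\dots,L_j-1$. The quantity in the statement equals $\int h\,d\Pi_j$, where $h(x,\R v)=\E\log(|D\Phi_1(x)v|/|v|)$ is bounded and continuous.

By Lemma \ref{erg}(ii), the marginals of $\Pi_j$ on $\Omega$ converge to the area. So $(\Pi_j)$ is tight, and any limit $\Pi$ is stationary with the area as marginal. It is absolutely continuous, by Lemma \ref{erg}(i) for $\mathcal F$. Its conditional measures on the projective line have no atoms, so they do not charge the exceptional direction. Hence $\frac1n\log|D\Phi_n(x)v|\to\lambda$ almost surely for $\Pi$-almost every $(x,\R v)$. By stationarity and bounded convergence, $\int h\,d\Pi=\lambda$.
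\end{proof}

\section{The passive scalar}\label{s6}

In this section $\mu$ is regular, and times are integers until the last subsection. Subsection \ref{pescape} shows that a particle leaves the region $\{z_0<z\le Z\}$ in a time of order $Z$. Subsection \ref{preturn} deduces that four particles which stay at depth at most $Z$ reach a fixed compact set in a comparable time. Subsection \ref{pexchange} shows that two of them can then be exchanged, and Subsection \ref{pend} concludes. The constants $c,C$ may change from line to line, but they never depend on $Z$ or $n$.

\subsection{Escape from the walls}\label{pescape}

A stroke fixes every point of the walls. Near $\Gamma_i$ it has the form
\[
(\theta,s)\mapsto\big(\theta+sA(\theta)+O(s^2),\ s-\tfrac12s^2A'(\theta)+O(s^3)\big),
\]
uniformly on the support of $\mu$. The second component follows from the first by conservation of area. The coefficient $A$ is the integral of the shear along the motion of the wall point. In this integral the two sides during which $\Gamma_i$ turns cancel each other. What remains is $A=b(\sigma_1(\theta+a)-\sigma_1(\theta))$ on $\Gamma_1$, and $A=a(\sigma_2(\theta)-\sigma_2(\theta+b))$ on $\Gamma_2$. So $\E A$ is the function $\bar A=\bar A_i$ of \eqref{Abar}.

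One stroke changes $z$ by $\frac12A'(\theta)+O(1/z)$. In particular, the increments of $z$ are bounded on $\Omega$ by a constant $C_0$. For a smooth periodic function $u(\theta)$ and an integer $l$, Taylor's formula gives
\begin{equation}\label{drift}
P(z^lu)-z^lu=z^{l-1}\Big(\bar Au'+\frac l2\bar A'u\Big)+O(z^{l-2}).
\end{equation}

\begin{lemma}\label{escape}
There are $z_0\geq1$ and $C$ such that, for all $Z>z_0$ and $x\in\Omega$,
\[
\Prob\big(z_0<z(\Phi_tx)\le Z\ \text{ for all }t\le CZ\big)\le\tfrac12 .
\]
\end{lemma}

\begin{proof}
For $z_0$ large, a particle stays near the same wall as long as $z>z_0$. So we work near one wall. The function $\bar A$ has zero mean, and we let $\Xi$ be a periodic primitive of $-\bar A$.

Call \emph{sources} the zeros of $\bar A$ at which $\bar A'>0$. Let $U$ be a union of small closed arcs around the sources, on which $\bar A'>0$. Let $U'$ be a union of smaller open arcs around them. Choose a smooth function $0\le\chi\le1$, equal to $1$ on $U'$ and to $0$ outside $U$, which decreases away from each source. Then $\bar A\chi'\le0$. We apply \eqref{drift} to three functions.

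First, $F_1=-z$ satisfies $PF_1-F_1\le-c$ for $\theta\in U$ and $z$ large.

Second, $F_2=z\exp(M\Xi)$ satisfies
\[
PF_2-F_2=\exp(M\Xi)\big(-M\bar A^2+\tfrac12\bar A'\big)+O(1/z).
\]
Outside $U'$, every zero of $\bar A$ has $\bar A'<0$. So for a large fixed $M$, we have $PF_2-F_2\le-c$ for $\theta\notin U'$ and $z$ large.

Third, let $F_3=\chi+\delta\,\Xi+M'\bar A'/z$, where $\delta>0$ is chosen so that $|\delta\,\Xi|\le1/32$. Then
\[
z^2(PF_3-F_3)\le-\delta z\bar A^2+C_1+M'\big(\bar A\bar A''-\tfrac12\bar A'^2\big)+O(M'/z),
\]
where $C_1$ does not depend on $M'$. The zeros of $\bar A$ are simple, so we can fix $M'$ such that $C_1+M'(\bar A\bar A''-\frac12\bar A'^2)\le-1$ near them. Away from them the first term dominates. Hence $PF_3\le F_3$ for all $\theta$ when $z$ is large.

We fix $z_0$ so that these three inequalities, and the bound $|F_3-\chi|\le1/16$, hold for $z\ge z_0-C_0$. Let $\tau$ be the exit time from $\{z_0<z\le Z\}$. Let $\tau_1$ be the first time at which $\theta\notin U$, and $\tau_2$ the first time after $\tau_1$ at which $\theta\in U'$, both capped at $\tau$. Up to time $\tau$ we have $|F_1|+|F_2|\le CZ$. Optional stopping therefore gives $\E\tau_1\le CZ$ and $\E(\tau_2-\tau_1)\le CZ$.

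Up to time $\tau$, the process $F_3+1/16$ is a nonnegative supermartingale. If $\tau_1<\tau$, it is at most $1/8$ at time $\tau_1$. If $\tau_2<\tau$, it is at least $1$ at time $\tau_2$. So $\Prob(\tau_2<\tau)\le1/8$, and Markov's inequality for $\tau_2$ finishes the proof.
\end{proof}

\subsection{Return to a compact set}\label{preturn}

For a chain in $\Omega^{(k)}$, let $\zeta$ be the first time at which one of the $k$ particles has depth greater than $Z$. We set
\[
\mathcal D_k=\{p\in\Omega^{(k)}:\ z(x_i)\le Z\text{ and }|x_i-x_j|\ge\exp(-Z)\text{ for all }i\ne j\}.
\]

\begin{lemma}\label{return}
For $k\geq1$ and $\varepsilon>0$, there are a compact set $K\subset\Omega^{(k)}$ and a constant $C$ such that
\[
\Prob(\Phi_tp\notin K,\ \zeta>t)\le\varepsilon\qquad\text{for all }Z>z_0,\ p\in\mathcal D_k,\ t\ge CZ .
\]
\end{lemma}

\begin{proof}
\emph{One particle.} Iterate Lemma \ref{escape}. With probability at least $1-\varepsilon/2$, before a time $CZ$, either $\zeta$ occurs or the particle visits the compact set $\{z\le z_0\}$. We conclude by the strong Markov property and Lemma \ref{erg}(iii).

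\emph{Two particles.} Choose $\Lambda$ such that every stroke in the support of $\mu$ is bi-Lipschitz on $\overline\Omega$ with constant $\exp\Lambda$. Let $K_1$ and $C_1$ be given by the case $k=1$ with the tolerance $\varepsilon_1=\varepsilon\lambda/(16(\Lambda+\lambda))$. By Lemma \ref{expand} and Taylor's formula, there are an integer $L$ and a number $d>0$ such that
\[
\E\log\frac{|\Phi_Lx-\Phi_Lx'|}{|x-x'|}\ge\frac{\lambda L}2\qquad\text{if }x\in K_1\text{ and }0<|x-x'|<d .
\]
Let $K_2=\{(x,x')\in K_1^2:|x-x'|\ge d\}$. Let $\tau$ be the first $j$ such that $\Phi_{jL}p\in K_2$ or $\zeta\le jL$. Put
\[
V_j=\log\frac{2}{|\Phi_{jL}x-\Phi_{jL}x'|}\ge0 .
\]
Let $B_j$ be the event that $\zeta>jL$ and one of the two particles is outside $K_1$ at time $jL$. On $\{\tau>j\}$, the conditional expectation of $V_{j+1}-V_j$ is at most
\[
-\frac{\lambda L}2+(\Lambda+\lambda)L\,\mathbf 1_{B_j}.
\]
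Moreover $\Prob(B_j)\le2\varepsilon_1$ when $jL\ge C_1Z$, and $V_0\le Z+1$. Summing over $j<n$, we get
\[
\frac{\lambda L}2\,\E\min(\tau,n)\le Z+1+(\Lambda+\lambda)\big(C_1Z+L+2\varepsilon_1nL\big).
\]
Hence $\Prob(\tau\ge n)\le\varepsilon/4+CZ/n$, which is at most $\varepsilon/2$ when $n$ is a large multiple of $Z$. We conclude by the strong Markov property and Lemma \ref{erg}(iii) with $K_0=K_2$.

\emph{More particles.} Apply the case $k=2$ to each pair, with the tolerance $\varepsilon/k^2$. Take for $K$ the set of $k$-tuples all of whose pairs lie in the resulting compact set.
\end{proof}

\subsection{Exchange of two particles}\label{pexchange}

Let $\iota$ be the map of $\Omega^{(4)}$ that exchanges $x_1$ and $x_2$. A function $F$ is \emph{odd} if $F\circ\iota=-F$. Write $\mathcal D=\mathcal D_4$ and $QF=\mathbf 1_{\mathcal D}P(\mathbf 1_{\mathcal D}F)$. This is the operator of the chain killed when it leaves $\mathcal D$. Both $P$ and $Q$ preserve oddness.

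\begin{lemma}\label{swap}
There are $c,C>0$ such that, for all large $Z$, all $n$ and all bounded odd $F$,
\[
\sup|Q^nF|\le C\exp(-cn/Z)\sup|F| .
\]
\end{lemma}

\begin{proof}
Assume that $|F|\le1$. Let $K$ be given by Lemma \ref{return} with $k=4$ and $\varepsilon=1/2$. By Lemma \ref{erg}(i), there is a ball $B\subset\Omega^{(4)}$, independent of $F$, on which the odd function $G=P^8F$ has oscillation at most $1$. So $G\le1/2$ on all of $B$, or $G\ge-1/2$ on all of $B$. By oddness, $G\le1/2$ on one of the sets $B$, $\iota B$, and $G\ge-1/2$ on the other.

By Lemma \ref{erg}(ii), there is $m$ such that $P^m(p,B)$ and $P^m(p,\iota B)$ are at least $|B|/2$ for all $p\in K$. Therefore
\[
|P^{m+8}F|\le1-|B|/4\quad\text{on }K .
\]
The paths of length $m+8$ issued from $K$ stay in a fixed compact subset of $\Omega^{(4)}$. For large $Z$ this subset lies in $\mathcal D$, so $Q^{m+8}F=P^{m+8}F$ on $K$.

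Now let $p\in\mathcal D$ and $t=\lceil CZ\rceil$. The probability that the chain is alive and outside $K$ at time $t$ is at most $1/2$. Thus $|Q^{t+m+8}F(p)|\le1-|B|/8$. The lemma follows by iteration.
\end{proof}

\subsection{The rate of mixing}\label{pend}

\begin{proof}[Proof of Theorem \ref{T3}\,(i)]
Let $n$ be large, and set $Z=n/(M\log n)$ with a constant $M$ to be chosen. Consider the random set
\[
S=\{x\in\Omega:\ z(\Phi_tx)\le Z\text{ for }t=0,\dots,n\}.
\]
A point outside $S$ either starts at depth greater than $Z$, or lies in $\{Z-C_0<z\le Z\}$ at some time $t<n$. The strokes preserve the area, so for every realization
\begin{equation}\label{lost}
|\Omega\setminus S|\le\frac CZ+\frac{Cn}{Z^2}\le C_M\frac{(\log n)^2}n .
\end{equation}

Let $|\rho|\le1$ and $|g|\le1$, and define
\[
I_n(\rho,g)=\iint_{S\times S}\rho(x)\big(g(\Phi_nx)-g(\Phi_nx')\big)\,dx\,dx' .
\]
The same integral over $\Omega\times\Omega$ equals $\int(\rho_n-\bar\rho)g$. Hence
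\begin{equation}\label{split}
\Big|\int_\Omega(\rho_n-\bar\rho)g\Big|\le|I_n(\rho,g)|+4\,|\Omega\setminus S| .
\end{equation}

The function $F=(g(x_1)-g(x_2))(g(x_3)-g(x_4))$ is odd, and
\[
I_n(\rho,g)^2=\int_{S^4}\rho(x_1)\rho(x_3)\,F(\Phi_np)\,dp .
\]
The $4$-tuples in which two particles come within distance $\exp(-Z)$ at some time $t\leq n$ have measure at most $Cn\exp(-2Z)$. Removing them and taking expectations, we obtain from Lemma \ref{swap}
\[
\E\,I_n(\rho,g)^2\le\sup|Q^nF|+Cn\exp(-2Z)\le Cn^{-cM}+Cn\exp(-2Z).
\]
We fix $M$ so that the right side is at most $Cn^{-14}$. This bound is uniform in $\rho$ and $g$.

To treat all $\rho$ and $g$ on one event, cut $\Omega$ by a square grid of mesh $1/n$ into at most $Cn^2$ cells $E_l$. Let
\[
\Sigma_n=\sum_{l,l'}|I_n(\mathbf 1_{E_l},\mathbf 1_{E_{l'}})| .
\]
Then $\E\Sigma_n\le Cn^{-3}$. By the Borel--Cantelli lemma, almost surely $\Sigma_n\le1/n$ for all large $n$.

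Now let $\|\rho\|\le1$ and $\|g\|\le1$. Extend them to functions of bounded variation in the plane, bounded by $1$, and average them on the squares of the grid. By Poincar\'e's inequality, this gives step functions bounded by $1$ at $L^1$ distance at most $C/n$ from $\rho$ and $g$. The form $I_n$ is bilinear, and
\[
|I_n(\rho,g)|\le2\min\big(\|\rho\|_{L^1}\|g\|_{L^\infty},\ \|\rho\|_{L^\infty}\|g\|_{L^1}\big).
\]
Therefore $|I_n(\rho,g)|\le\Sigma_n+C/n$. Together with \eqref{lost} and \eqref{split}, this proves the estimate at integer times.

For $n\le t\le n+1$, the maps $\Phi_t\circ\Phi_n^{-1}$ preserve the area and are uniformly bi-Lipschitz. They change $\|g\|$ by a bounded factor, so the estimate holds at all times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}\,(ii)]
The $s$-components of $X_1$ and $X_2$ are $O(s^2)$, so $X_1z$ and $X_2z$ are bounded on $\Omega$. Choose $z_1$ so large that $\rho$ vanishes on $\{z>z_1\}$ and that $z=1/s$ on this set. Then $\rho_t$ vanishes on
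\[
E_t=\Big\{z>z_1+C\int_0^t(|\omega_1|+|\omega_2|)\Big\}.
\]
This set consists of two circular collars, so $\|\mathbf 1_{E_t}\|\le C$. Its area is at least $c\,(1+\int_0^t(|\omega_1|+|\omega_2|))^{-1}$. Testing $\rho_t-\bar\rho$ against $-\mathbf 1_{E_t}$ gives $\|\rho_t-\bar\rho\|_*\ge\bar\rho\,|E_t|/C$.
\end{proof}

\section{Conclusion}\label{s7}

We set out to decide whether two rigid rotating walls can mix a Stokes fluid, and how fast. Theorem \ref{T1} shows that eccentricity plays for fluid particles the role that the plane wall plays for the swimmer of \cite{AG}, with no restriction on the number of particles. Theorem \ref{T2} shows that an arbitrarily small random error leaves no island. Theorem \ref{T3} identifies the optimal exponent of mixing as $1$, and shows that a randomly perturbed rectangular stroke attains it.

Several questions remain. We have not removed the factor $(\log t)^2$. Optimality is proved for the norm $\|\cdot\|_*$; in weaker norms such as $(H^1)'$, the unmixed layer gives a smaller lower bound, and the best exponent may be different. At an eccentricity where (H) fails, one particle never moves and Theorem \ref{T1} is false, but we do not know whether Theorem \ref{T3}\,(i) persists. Finally, the randomness is essential to our proof, and we do not know whether an exactly periodic protocol can mix the whole fluid.

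\end{document}
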